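# Sharp decay thresholds for the reducibility of the quantum harmonic oscillator on $\mathbb R^d$ with a quasiperiodic in time potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the harmonic oscillator on $\mathbb R^d$, perturbed by a small potential which is analytic and quasiperiodic in time with $n$ frequencies, is reducible for most frequencies as soon as the potential is $O((\ln|x|)^{-\iota})$ with $\iota>n$. For $d=1$ the decay $O((\ln\ln|x|)^{-\iota})$ with $\iota>n$ is enough. No smoothness in $x$ is needed. The exponent $n$ is sharp, for the first rate when $d\ge2$ and for the second when $d=1$: at $\iota=n$ we construct a smooth potential for which reducibility in operator norm fails for almost every frequency. This answers in the negative a question of Eliasson on bounded potentials.

## 1. Introduction

The subject of this paper is the equation
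$$i\partial_tu=(-\Delta+|x|^2)u+\varepsilon V(\omega t,x)u,\qquad x\in\mathbb R^d, \tag{1.1}$$
where $\varepsilon>0$ is small, the frequency $\omega$ ranges over $\mathcal D=[0,2\pi]^n$, and the real potential $V(\varphi,x)$ is analytic in $\varphi\in\mathbb T^n$. Let $U(t,\varphi)$ be the propagator from time $0$ to time $t$ for the potential $V(\varphi+\omega t,x)$. We call (1.1) *reducible* if
$$U(t,\varphi)=\Psi(\varphi+\omega t)\,e^{-itH}\,\Psi(\varphi)^{-1} \tag{1.2}$$
for a self-adjoint $H$ and unitary operators $\Psi(\varphi)$ on $L^2(\mathbb R^d)$ which depend continuously on $\varphi$ in operator norm. We determine how fast $V$ must decay for this to hold for most $\omega$.

The KAM approach to such questions is due to Bambusi and Graffi [BG] and, in higher dimension, to Eliasson and Kuksin [EK]. For $d=1$, Grébert and Thomann [GT] treated polynomially decaying potentials, and Wang and Liang [WL] logarithmically decaying ones. Grébert and Paturel [GP] reached every dimension, for potentials in the weighted Sobolev space $\mathcal H^s$ with $s>2(d-2)$ (any $s\geq0$ if $d=1$). The weakest decay known to suffice in every dimension is due to Liang and Wang [LW1]. They assume $|V|\le C(\ln(e+|x|))^{-\iota}$ with $\iota\ge n+d+1$, and exclude a set of frequencies of measure $O(\varepsilon^{1/6})$.

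In 2011 Eliasson asked whether, for $d=1$, it is enough that $V$ be smooth and bounded (see [WL, LW2, HW]). The answer is positive if $|x\partial_xV|\le C$ [LW2], and more generally if $|\partial_xV|\le C\langle x\rangle^\delta$ with $\delta<1$. The latter result is due to Haus and Wang [HW], who record the general question as open.

Let us fix the notation. The operator $T=-\Delta+|x|^2$ has eigenvalues $w\in d+2\mathbb N$, eigenspaces $E_w$ of dimension at most $w^{d-1}$, and spectral projections $P_w$. We set $\mathcal H^s=D(T^{s/2})$ with norm $\|T^{s/2}u\|$, and $\Pi Q=\sum_wP_wQP_w$. For $k\in\mathbb Z^n$ we put $|k|=\sum|k_i|$. Let
$$L_1(x)=\ln(e+|x|),\qquad L_2(x)=\ln(e+L_1(x)).$$
We use the Banach spaces
$$X_{i,\iota}=\{f:\ L_i^\iota f\in L^\infty\},\qquad Y_\iota=\{f\in L^\infty(\mathbb R):\ \langle x\rangle^{-1}f'\in X_{2,\iota}\}.$$
We say that $V=\sum_kV_ke^{ik\cdot\varphi}$ is *$\sigma$-analytic with values in $X$* if $\sum_ke^{\sigma|k|}\|V_k\|_X<\infty$. A bound in $X$ on any wider complex strip implies this.

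**Definition 1.1.** A real potential is *admissible* if, for some $\sigma>0$, it is $\sigma$-analytic with values in one of the following spaces:

- **(A)** $X_{1,\iota}+L^p$, where $d\geq1$, $\iota>n$, $2\le p<\infty$ and $p>d$;
- **(B)** $X_{2,\iota}$, where $d=1$ and $\iota>n$;
- **(C)** $Y_\iota$, where $d=1$ and $\iota>n+1$.

**Theorem 1.2.** *Let $V$ be admissible. Let $s\ge0$ be such that $V$ is $\sigma$-analytic with values in $\mathcal L(\mathcal H^{s+2},\mathcal H^s)$; the choice $s=0$ is always allowed. There are $c,C>0$ such that, for $0<\gamma\le1$ and $0<\varepsilon\le c\gamma$, there is a closed set $\mathcal D_{\varepsilon,\gamma}\subset\mathcal D$ with*
$$\operatorname{meas}(\mathcal D\setminus\mathcal D_{\varepsilon,\gamma})\le C\gamma$$
*on which (1.1) is reducible.*

*More precisely, for $\omega\in\mathcal D_{\varepsilon,\gamma}$, (1.2) holds with $H=T+Z$, where $Z=\Pi Z$ is bounded and Hermitian. The map $\Psi$ is holomorphic on $|\operatorname{Im}\varphi|_\infty<\sigma/2$, and there*
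$$\|\Psi(\varphi)^{\pm1}-\mathrm{Id}\|_{\mathcal L(\mathcal H^r)}\le C\varepsilon/\gamma\quad(0\le r\le s+2),\qquad \|Z-\varepsilon\Pi V_0\|\le C\varepsilon^2/\gamma.$$

With $\gamma=\varepsilon/c$, the excluded set has measure $O(\varepsilon)$. The usual dynamical and spectral consequences follow.

**Corollary 1.3.** *For $\omega\in\mathcal D_{\varepsilon,\gamma}$ and $0\le r\le s+2$, every solution of (1.1) with $u(0)\in\mathcal H^r$ is almost periodic in $\mathcal H^r$ and satisfies*
$$(1-C\varepsilon/\gamma)\|u(0)\|_{\mathcal H^r}\le\|u(t)\|_{\mathcal H^r}\le(1+C\varepsilon/\gamma)\|u(0)\|_{\mathcal H^r}.$$
*The Floquet operator $-i\omega\cdot\nabla_\varphi+T+\varepsilon V$ has pure point spectrum.*

Our second theorem shows that the exponent in (A), for $d\ge2$, and the exponent in (B) cannot be lowered.

**Theorem 1.4.** *For all $d,n\ge1$ there is a real $V\in C^\infty(\mathbb T^n\times\mathbb R^d)$ such that, for almost every $\omega\in\mathcal D$ and every $0<\varepsilon\le1$, equation (1.1) is not reducible. Moreover:*

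- *if $d\ge2$, then $V$ is $1$-analytic with values in $X_{1,n}$, and $\nabla_xV$ is bounded;*
- *if $d=1$, then $V$ is $1$-analytic with values in $X_{2,n}\cap Y_n$.*

Let us describe the proofs. We follow the KAM scheme of [EK, GP], with subexponential small divisors as in [WL], and add two ingredients.

The first is the integral formula of Bhatia, Davis and McIntosh [BDM] for the Sylvester equation. It solves the homological equation with no loss in the dimension of the blocks. We combine it with an observation from [HW]: the equation itself controls the commutator of its solution with $T$.

The second is a count of the pairs of eigenvalues that can resonate with a Fourier mode $k$. For $d=1$ we use differences of consecutive eigenvalues, as in [LW2, HW]. The new point is that, for any bounded potential, boundedly many of these differences are large in each dyadic block. This produces the second logarithm.

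For Theorem 1.4 we place exponentially many resonators for each $k$ in disjoint regions of space. Almost every $\omega$ excites infinitely many of them.

**Remark 1.5.** Case (A) contains the potentials of [LW1]. It also contains those of [GP], whose sign convention differs from ours by a complex conjugation. Indeed, the Sobolev space $H^s$ embeds in an allowed $L^p$ if $s>d/2-1$ (if $s\geq0$ when $d=1$), and then functions of $\mathcal H^s$ multiply $\mathcal H^{s+2}$ into $\mathcal H^s$. We do not reprove the smoothing property of $\Psi-\mathrm{Id}$ obtained in [GP], which uses polynomial decay. Case (C) contains the potentials of [HW]. For that case the range $n<\iota\le n+1$ remains open.

**Remark 1.6.** The conjugations in [GP, LW1, LW2, HW] are analytic in operator norm, so Theorem 1.4 rules out any conclusion of their type. It does not exclude conjugations that are merely strongly continuous. It does not assert continuous Floquet spectrum or growth of Sobolev norms.

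## 2. Reducibility theorem

Below, the constants $c,C$ never depend on $\varepsilon$, $\gamma$, $\omega$ or the step of the iteration.

### 2.1. Setting

**Infinite matrices.** Fix a nonincreasing weight $0<g(w)\le1$. Let $\mathcal M$ and $\mathcal M^+$ be the Banach spaces of matrices, in the Hermite basis, with norms
$$|Q|=\sup_w\frac{\max(\|QP_w\|,\|Q^*P_w\|)}{g(w)},\qquad |S|_+=|S|+|[T,S]|.$$
The following lemma is proved in Appendix A.

**Lemma 2.1.**

1. *$\|Q\|_{\mathcal L(\mathcal H^2,L^2)}\le C|Q|$.*
2. *$\|S\|_{\mathcal L(\mathcal H^r)}\le C|S|_+$ for $0\le r\le2$.*
3. *$|SQ|+|QS|\le C|S|_+|Q|$ and $|SS'|_+\le C|S|_+|S'|_+$.*

**Normal form.** A *normal form* is an operator $N=T+Z$ with $Z=Z^*=\Pi Z\in\mathcal M$. Its eigenvalues are $\lambda_a=w_a+\mu_a$. Here $a=(w,l)$, $w_a=w$, and $\mu_a$ is the $l$-th eigenvalue of $Z|_{E_w}$ in increasing order. We have $|\mu_a|\le|Z|g(w_a)$. By Weyl's inequality, $\mu_a$ is a $1$-Lipschitz function of $Z$.

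**Parameter.** For $A$ depending on $\omega$ in a closed set $\mathcal O\subset\mathcal D$, put $|A|^{\mathcal O}=\sup_{\mathcal O}|A|+\gamma\operatorname{Lip}_{\mathcal O}A$. For $Q=\sum Q_ke^{ik\cdot\varphi}$, put
$$[Q]_\sigma^{\mathcal O}=\sum_ke^{\sigma|k|}|Q_k|^{\mathcal O}.$$
The norm $[\,\cdot\,]_{\sigma+}^{\mathcal O}$ is built in the same way from $|\cdot|_+$. Lemma 2.1(3) extends to these norms. We call $Q$ Hermitian if $Q_{-k}=Q_k^*$, and we write $\partial_\omega=\omega\cdot\nabla_\varphi$.

### 2.2. Hypotheses on the perturbation

Let $Q$ be Hermitian and independent of $\omega$, with $[Q]_\sigma<\infty$. When $d=1$, let $h_m$, $m\geq0$, be the Hermite functions, and set
$$\Sigma h_m=h_{m+1},\qquad W_m=\langle T-2m-1\rangle^{-1},$$
$$d_m(A)=\|W_m[A,\Sigma]W_m\|,\qquad D_m=\sum_kd_m(Q_k).$$

**Hypothesis H1.** $g=L_1^{-\iota}$ with $\iota>n$.

**Hypothesis H2.** $d=1$, $\ \sum_{m\le M}D_m^5\le C\ln(M+2)$ for all $M\ge0$, and one of the following holds:

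- (a) $g=L_2^{-\iota}$ with $\iota>n$;
- (b) $D_m\le CL_2(m)^{-\iota}$ with $\iota>n+1$.

### 2.3. The reducibility theorem

**Theorem 2.2.** *Assume H1 or H2. For $0<\gamma\le1$ and $0<\varepsilon\le c\gamma$ there are a closed set $\mathcal O\subset\mathcal D$ with $\operatorname{meas}(\mathcal D\setminus\mathcal O)\le C\gamma$ and, for $\omega\in\mathcal O$, a normal form $T+Z$ and a map $\Psi$, unitary for real $\varphi$, such that*
$$(T+\varepsilon Q)\Psi-i\partial_\omega\Psi=\Psi(T+Z)\quad\text{on }\mathcal H^2, \tag{2.1}$$
$$[\Psi-\mathrm{Id}]^{\mathcal O}_{(3\sigma/4)+}\le C\varepsilon/\gamma,\qquad|Z-\varepsilon\Pi Q_0|\le C\varepsilon^2/\gamma.$$

The proof is in Section 4.

## 3. Application to the quantum harmonic oscillator

### 3.1. Verification of the hypotheses

We take $g=L_1^{-\iota}$, $g=L_2^{-\iota}$ and $g=1$ in cases (A), (B) and (C) respectively. Let $X$ be the corresponding space of Definition 1.1.

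**Lemma 3.1.** *Multiplication by $f\in X$ belongs to $\mathcal M$, and $|f|_{\mathcal M}\le C\|f\|_X$.*

*Proof.* Case (C) is trivial. For the others we argue as in [LW1]. Let $2\le p<\infty$, $p>d$ and $1/q=1/2-1/p$. By Koch and Tataru [KT, Corollary 3.2], $\|P_w\|_{L^2\to L^q}\le Cw^{-\beta}$ for some $\beta>0$. Hence $\|fP_w\|\le Cw^{-\beta}\|f\|_{L^p}$.

If $f\in X_{i,\iota}$ has norm one, split it at $|x|=w^{\beta p/2d}$. The inner part has $L^p$ norm at most $Cw^{\beta/2}$. The outer part is bounded by $CL_i(w)^{-\iota}$. ∎

**Lemma 3.2.** *Let $d=1$.*

1. *For $f\in L^\infty$ and $M\ge1$, $\ \sum_{M\le m<2M}d_m(f)^5\le C\|f\|_\infty^5$.*
2. *For $f\in Y_\iota$, $\ d_m(f)\le CL_2(m)^{-\iota}\|f\|_{Y_\iota}$.*

*Proof.* We begin with three estimates. Since $\Sigma W_m=W_{m+1}\Sigma$, $W_{m\pm1}\le3W_m$ and $x^2\le T$,
$$d_m(f)\le C\|W_mfW_m\|,\qquad\|\langle x\rangle W_m\|\le C\sqrt{m+1}. \tag{3.1}$$
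The operator $\mathcal A=(x-\partial_x)/\sqrt2$ satisfies $\mathcal Ah_q=\sqrt{q+1}\,h_{q+1}$ and $[f,\mathcal A]=f'/\sqrt2$. The product of $(m+1)^{-1/2}\mathcal A-\Sigma$ with $W_m$, on either side, has norm at most $C/(m+1)$. Therefore
$$d_m(f)\le\frac{\|f'W_m\|}{\sqrt{m+1}}+\frac{C\|f\|_\infty}{m+1}. \tag{3.2}$$
Splitting $f'$ at $|x|=(m+1)^{1/4}$ and using (3.1) gives assertion (2).

For (1) we use the classical formula [F, §1.9]
$$\widehat{h_qh_{q+l}}(\xi)=(-i\operatorname{sgn}\xi)^l\,\mathcal L_q^l(\xi^2/2),\qquad l\geq0.$$
Here $\mathcal L^l_q(t)=\sqrt{q!/(q+l)!}\;t^{l/2}e^{-t/2}L_q^l(t)$, $q\geq0$, are the Laguerre functions, which are orthonormal in $L^2(0,\infty)$. For fixed $l$, these Fourier transforms are thus orthogonal in $L^2(|\xi|\,d\xi)$, with norm $\sqrt2$. Bessel's inequality gives, for $f\in L^2$ and uniformly in $l$,
$$\sum_q|\langle fh_q,h_{q+l}\rangle|^2\le C\int|\hat f(\xi)|^2\frac{d\xi}{|\xi|}.$$
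We bound the operator norm by the Hilbert–Schmidt norm and use $\sum_m\langle q-m\rangle^{-2}\langle q+l-m\rangle^{-2}\le C\langle l\rangle^{-2}$. This yields
$$\sum_m\|W_mfW_m\|^2\le C\int|\hat f(\xi)|^2\frac{d\xi}{|\xi|}. \tag{3.3}$$

Now let $\|f\|_\infty\le1$, $0<\eta<1$, $M\ge1/\eta$ and $M\le m<2M$. Fix $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Write $f=f_1+f_2+f_3$ with
$$f_1=f\mathbf 1_{|x|>\sqrt M/\eta},\qquad\hat f_2(\xi)=\chi\big(\xi/(\eta\sqrt M)\big)\,\widehat{(f-f_1)}(\xi).$$
By (3.1), $d_m(f_1)\le C\eta$. We have $\|f_2\|_\infty\le C$ and $\|f_2'\|_\infty\le C\eta\sqrt M$, so (3.2) gives $d_m(f_2)\le C\eta$. By (3.1) and (3.3),
$$\sum_md_m(f_3)^2\le C(\eta\sqrt M)^{-1}\|f-f_1\|_{L^2}^2\le C\eta^{-2}.$$
Consequently
$$\#\{m\in[M,2M):\ d_m(f)>C\eta\}\le C\eta^{-4}.$$
This bound is trivial when $M<1/\eta$. Since $d_m(f)\le2$, summing over dyadic values of $\eta$ proves (1). ∎

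### 3.2. Proof of Theorem 1.2 and Corollary 1.3

Take $Q=V$. By Lemma 3.1, $[Q]_\sigma<\infty$, and H1 holds in case (A). In cases (B) and (C), H2 follows from Lemma 3.2, Minkowski's inequality in $k$, and a sum over dyadic blocks. So Theorem 2.2 applies.

By Lemma 2.1(1), $T+\varepsilon V(\varphi)$ is self-adjoint on $\mathcal H^2$ for real $\varphi$. By (2.1), $\Psi(\varphi+\omega t)e^{-it(T+Z)}v$ solves the equation for every $v\in\mathcal H^2$. This is (1.2). The bound on $G=\Psi-\mathrm{Id}$ for $r\le2$ follows from Lemma 2.1(2).

For larger $r$, rewrite (2.1) as
$$(T+\varepsilon V)G=G(T+Z)+i\partial_\omega G+Z-\varepsilon V.$$
By interpolation, $V$ is analytic with values in $\mathcal L(\mathcal H^{r+2},\mathcal H^r)$ for all $0\le r\le s$. For small $\varepsilon$, $T+\varepsilon V$ is therefore an isomorphism between these spaces, with uniformly bounded inverse.

Suppose that $G$ is holomorphic and $O(\varepsilon/\gamma)$ in $\mathcal L(\mathcal H^r)$ on a strip, with $r\le s$. The identity and Cauchy's estimate give the same property in $\mathcal L(\mathcal H^{r+2})$ on any narrower strip. Finitely many steps reach every $r\le s+2$ on the strip of width $\sigma/2$. A Neumann series gives the bound on $\Psi^{-1}$. This proves Theorem 1.2.

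The group $e^{-it(T+Z)}$ preserves the finite dimensional spaces $E_w$. It is therefore isometric on each $\mathcal H^r$, with almost periodic orbits. If $(e_a)$ is an orthonormal eigenbasis of $T+Z$, the functions $e^{ik\cdot\varphi}\Psi(\varphi)e_a$ form an orthogonal basis of Floquet eigenfunctions. Corollary 1.3 follows. ∎

## 4. Proof of Theorem 2.2

### 4.1. General strategy

Let $N$ be a normal form and $Q$ a Hermitian perturbation. We look for a skew-Hermitian $S$ such that
$$B:=-i\partial_\omega S+[N,S]=\Pi Q_0+R-Q,\qquad R=\sum_{|k|>K}Q_ke^{ik\cdot\varphi}. \tag{4.1}$$
If $S$ takes values in $\mathcal M^+$, then $e^{tS}$ preserves $\mathcal H^2$. Differentiating $e^{-tS}(-i\partial_\omega+N)e^{tS}$ in $t$ gives
$$e^{-S}(-i\partial_\omega+N+Q)e^S=-i\partial_\omega+N+\Pi Q_0+Q^+,$$
where
$$Q^+=R+\int_0^1(e^{-tS}Be^{tS}-B)\,dt+e^{-S}Qe^S-Q. \tag{4.2}$$
We iterate this transformation, and estimate the excluded frequencies afterwards.

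### 4.2. Homological equation

**Lemma 4.1.** *Let $N=T+Z$ be a normal form with $|Z|\le1$. Let $\Omega\in\mathbb R$, $0<\kappa\le1$ and $A\in\mathcal M$. In an orthonormal eigenbasis of $N$ adapted to the spaces $E_w$, assume that $|\Omega+\lambda_a-\lambda_b|\ge\kappa$ whenever $A_{ab}\neq0$. Define $S_{ab}=A_{ab}/(\Omega+\lambda_a-\lambda_b)$ for these entries and $S_{ab}=0$ otherwise. Then*
$$|S|\le C\kappa^{-1}|A|,\qquad|S|_+\le C\langle\Omega\rangle\kappa^{-1}|A|.$$

*Proof.* Choose $f\in C^\infty(\mathbb R)$ with $f(y)=1/y$ for $|y|\ge1$. Since $f\in H^1(\mathbb R)$, we have $f(y)=\int F(t)e^{ity}dt$ with $F\in L^1$. Comparing matrix entries, we get the formula of [BDM]:
$$S=\int_{\mathbb R}F(\kappa t)\,e^{it\Omega}\,e^{itN}Ae^{-itN}\,dt\quad\text{on each }E_w.$$
The group $e^{itN}$ is unitary and commutes with $P_w$, so conjugation by it preserves $|\cdot|$. This proves the first bound. The second follows from $[T,S]=A-\Omega S-[Z,S]$. ∎

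**Proposition 4.2.** *Let $|Z|^{\mathcal O}\le\gamma/4$, $\kappa_0=\gamma$ and $0<\kappa_k\le\gamma$. Assume that on $\mathcal O$*
$$|k\cdot\omega+\lambda_a-\lambda_b|\ge\kappa_k\qquad\text{for all }a,b\text{ and }0<|k|\le K. \tag{4.3}$$
*Then (4.1) has a skew-Hermitian solution with $S_k=0$ for $|k|>K$ and*
$$|S_k|_+^{\mathcal O}\le C\langle k\rangle^2\gamma\kappa_k^{-2}|Q_k|^{\mathcal O}.$$

*Proof.* For $|k|\le K$, we solve $(k\cdot\omega)S_k+[N,S_k]=B_k$ by Lemma 4.1. For $k=0$ the lemma applies because $B_0$ has no diagonal blocks and $|\lambda_a-\lambda_b|\ge1$ when $w_a\ne w_b$. The explicit formula gives $S_{-k}=-S_k^*$.

Let $\Delta$ denote the difference of the values at $\omega$ and $\omega'$. Then
$$(k\cdot\omega)\Delta S_k+[N(\omega),\Delta S_k]=\Delta B_k-k\cdot(\omega-\omega')S_k(\omega')-[\Delta Z,S_k(\omega')].$$
The right side has norm at most $C\big(\operatorname{Lip}Q_k+\langle k\rangle\kappa_k^{-1}\sup|Q_k|\big)|\omega-\omega'|$. For $k=0$, neither it nor $\Delta S_0$ has diagonal blocks. A second application of Lemma 4.1 gives the Lipschitz bound. ∎

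### 4.3. Iterative lemma

Choose $\rho_0\in(0,1)$ so close to $1$ that $\tau>n$, where $\tau=\rho_0\iota$ under H1 or H2(a), and $\tau=\rho_0\iota-1$ under H2(b). Fix $\rho\in(\rho_0,1)$. Set $\sigma_0=\sigma$, $\theta_0=(1+[Q]_\sigma)\varepsilon/\gamma$, and
$$\theta_\nu=\theta_0^{(3/2)^\nu},\qquad\delta_\nu=\frac{\sigma}{8(\nu+1)^2},\qquad\sigma_{\nu+1}=\sigma_\nu-\delta_\nu,\qquad K_\nu=\delta_\nu^{-1}\ln\theta_\nu^{-1},$$
$$\kappa_{\nu,k}=\gamma2^{-\nu}|k|^{-\tau}e^{-|k|^\rho}\quad(k\ne0).$$
Note that $\sigma_\nu>3\sigma/4$. We start from $Z^0=0$, $Q^0=\varepsilon Q$, $\Psi^0=\mathrm{Id}$ and
$$\mathcal D_0=\{\omega\in\mathcal D:\ \operatorname{dist}(k\cdot\omega,2\mathbb Z)\ge2\gamma|k|^{-\tau}\ \text{for all }k\ne0\}.$$
Since $\tau>n$, $\operatorname{meas}(\mathcal D\setminus\mathcal D_0)\le C\gamma$.

Given the objects at step $\nu$, let $\mathcal D_{\nu+1}\subset\mathcal D_\nu$ be the closed set on which (4.3) holds for $T+Z^\nu$, $K_\nu$ and $\kappa_{\nu,k}$. Let $S^\nu$ be given by Proposition 4.2 and $Q^{\nu+1}$ by (4.2). Put $Z^{\nu+1}=Z^\nu+\Pi Q_0^\nu$ and $\Psi^{\nu+1}=\Psi^\nu e^{S^\nu}$. With $\mathcal K=-i\partial_\omega+T+\varepsilon Q$, we then have on $\mathcal D_\nu$
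$$\mathcal K\Psi^\nu=\Psi^\nu(-i\partial_\omega+T+Z^\nu+Q^\nu). \tag{4.4}$$

**Lemma 4.3.** *If $\theta_0$ is small enough, the construction is defined for all $\nu$, and on $\mathcal D_\nu$*
$$[Q^\nu]_{\sigma_\nu}\le\gamma\theta_\nu,\qquad|Z^\nu|^{\mathcal D_\nu}\le2\gamma\theta_0,\qquad[\Psi^\nu-\mathrm{Id}]_{\sigma_\nu+}\le C\theta_0.$$

*Proof.* Since $\rho<1$, there is $b>0$ such that
$$4^\nu\sup_{k\ne0}|k|^{2\tau+2}e^{2|k|^\rho-\delta_\nu|k|}\le\Gamma_\nu:=\exp\big(C(\nu+1)^b\big).$$
Assume the first two bounds at step $\nu$. Proposition 4.2 gives $[S^\nu]_{\sigma_{\nu+1}+}\le C\Gamma_\nu\theta_\nu$. By (4.2) and Lemma 2.1,
$$[Q^{\nu+1}]_{\sigma_{\nu+1}}\le\big(e^{-\delta_\nu K_\nu}+C\Gamma_\nu\theta_\nu\big)\gamma\theta_\nu\le C\gamma\Gamma_\nu\theta_\nu^2. \tag{4.5}$$
As $\theta_0\to0$, we have $\sup_\nu\Gamma_\nu\theta_\nu^{1/2}\to0$. So the right side of (4.5) is at most $\gamma\theta_{\nu+1}$. The other two bounds follow from $\sum\theta_\nu\le2\theta_0$ and $\sum\Gamma_\nu\theta_\nu\le C\theta_0$. ∎

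### 4.4. The excluded frequencies

Put $J_k=2\pi|k|+2$. Let $\lambda_a=w_a+\mu_a$ be the eigenvalues of $T+Z^\nu$.

**Lemma 4.4.** *For each $k\ne0$ there is a set $\mathcal P_k$ of at most $Ce^{|k|^\rho}$ pairs $(a,b)$, independent of $\omega$ and $\nu$, with the following property for $\theta_0$ small. If $\omega\in\mathcal D_\nu$, $|k|\le K_\nu$, $|w_a-w_b|\le J_k$ and $(a,b)\notin\mathcal P_k$, then*
$$|\mu_a-\mu_b|\le\gamma|k|^{-\tau}. \tag{4.6}$$

*Proof under H1.* Let $M_k=\exp(|k|^{\rho_0})$. Let $\mathcal P_k$ consist of the pairs with $w_a,w_b\le M_k+J_k$. There are at most $(M_k+J_k)^{2d}\le Ce^{|k|^\rho}$ of them. For the other pairs under consideration, $w_a,w_b\ge M_k$. Hence
$$|\mu_a|+|\mu_b|\le4\gamma\theta_0g(M_k)\le4\gamma\theta_0|k|^{-\tau}. \tag{4.7}$$

*Proof under H2.* We index the eigenvalues by $m\in\mathbb N$, with $w_m=2m+1$. We first show that
$$|\mu_{m+1}-\mu_m|\le C\varepsilon D_m+C\gamma\theta_\nu. \tag{4.8}$$
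Let $F_m=\Psi^\nu h_m\in L^2(\mathbb T^n\times\mathbb R)$, with normalized measure on $\mathbb T^n$. By (4.4) and Lemma 4.3,
$$\|(\mathcal K-\lambda_m)F_m\|\le\gamma\theta_\nu,\qquad\|W_m^{-1}(F_m-h_m)\|\le C\theta_0.$$
The operator $\mathcal K$ is symmetric, and $[\mathcal K,\Sigma]=2\Sigma+\varepsilon[Q,\Sigma]$. Therefore
$$(\lambda_{m+1}-\lambda_m-2)\langle F_{m+1},\Sigma F_m\rangle=\varepsilon\langle F_{m+1},[Q,\Sigma]F_m\rangle+O(\gamma\theta_\nu).$$
The scalar product on the left is $1+O(\theta_0)$, and the one on the right is $O(D_m)$. This proves (4.8).

Now let $M_k=\exp\exp(|k|^{\rho_0})$ and
$$\mathcal B_k=\{q\le M_k+J_k:\ D_q>|k|^{-\tau-1}\}.$$
By H2, $\#\mathcal B_k\le C|k|^{5\tau+5}e^{|k|^{\rho_0}}$. Let $\mathcal P_k$ consist of the pairs whose two entries lie within distance $J_k$ of one point of $\mathcal B_k$. Then $\#\mathcal P_k\le Ce^{|k|^\rho}$.

Consider a remaining pair $m<m'$ with $2(m'-m)\le J_k$. If $m>M_k$ and H2(a) holds, (4.7) applies. In all other cases $D_q\le C|k|^{-\tau-1}$ for $m\le q<m'$: this follows from the definition of $\mathcal B_k$ if $m\le M_k$, and from H2(b) if $m>M_k$. Summing (4.8), we obtain
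$$|\mu_{m'}-\mu_m|\le C\gamma|k|^{-\tau}\big(\theta_0+\theta_\nu K_\nu^{\tau+1}\big).$$
Since $K_\nu\le C(\ln\theta_\nu^{-1})^3$, (4.6) holds for small $\theta_0$. ∎

Let $\omega\in\mathcal D_\nu$ and $0<|k|\le K_\nu$. If $|w_a-w_b|>J_k$, the divisor in (4.3) is at least $1$. If $|w_a-w_b|\le J_k$ and $(a,b)\notin\mathcal P_k$, it is at least $\gamma|k|^{-\tau}$, by (4.6) and the definition of $\mathcal D_0$. So only the pairs in $\mathcal P_k$ can violate (4.3).

For such a pair, choose $i$ with $k_i\ne0$. The function $\mu_a-\mu_b$ has Lipschitz constant at most $4\theta_0\le1/2$. On each line parallel to the $i$-th axis, the set of $\omega\in\mathcal D_\nu$ violating (4.3) thus has diameter at most $4\kappa_{\nu,k}$. By Fubini's theorem,
$$\operatorname{meas}(\mathcal D_\nu\setminus\mathcal D_{\nu+1})\le C\sum_{k\neq0}\kappa_{\nu,k}\,\#\mathcal P_k\le C\gamma2^{-\nu}\sum_{k\ne0}|k|^{-\tau}\le C\gamma2^{-\nu}. \tag{4.9}$$

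### 4.5. Passage to the limit

Let $\mathcal O=\bigcap\mathcal D_\nu$. By (4.9), $\operatorname{meas}(\mathcal D\setminus\mathcal O)\le C\gamma$. On $\mathcal O$, the sequence $Z^\nu$ converges in $\mathcal M$ and $Q^\nu\to0$. Since $\sum\Gamma_\nu\theta_\nu\le C\theta_0$, the sequence $\Psi^\nu-\mathrm{Id}$ converges in the norm $[\,\cdot\,]_{(3\sigma/4)+}$. The limit of (4.4) is (2.1). Finally, (4.5) gives
$$|Z-\varepsilon\Pi Q_0|\le C\gamma\sum_\nu\Gamma_\nu\theta_\nu^2\le C\varepsilon^2/\gamma.$$
This proves Theorem 2.2. ∎

## 5. Proof of Theorem 1.4

### 5.1. An obstruction to reducibility

If (1.2) holds, the uniform continuity of $\Psi$ implies
$$\sup_t\|U(t,0)-U(t,\varphi')\|\longrightarrow0\qquad\text{as }\varphi'\to0. \tag{5.1}$$
Resonances with large $k$ contradict this property.

**Lemma 5.1.** *Let $V$ be bounded and smooth, and let $\mathsf b(x)$ be real with $|\mathsf b|\le1$. Let $0<\zeta\le\eta\le1$ and $k\cdot\omega\ge1$. Suppose that $\psi_1,\psi_2\in\mathcal H^2$ have $L^2$ norm at most one, that $\lambda_1,\lambda_2\in\mathbb R$, and that for $l=1,2$ and all $\varphi$*
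$$\|(T+\varepsilon V(\varphi)-\lambda_l-\eta\cos(k\cdot\varphi)\mathsf b)\psi_l\|\le\zeta,\qquad|\lambda_2-\lambda_1-k\cdot\omega|\le\zeta. \tag{5.2}$$
*Set $\beta=\langle\mathsf b\psi_1,\psi_2\rangle$ and $\varphi'=\pi k/(k\cdot k)$. Then, with an absolute constant $C$,*
$$\sup_t\|U(t,0)-U(t,\varphi')\|\ge|\beta|^2/8-C(\eta+\zeta/\eta).$$

*Proof.* Let $u(t)=U(t,\varphi)\psi_1$ with $t\ge0$. Duhamel's formula gives $\|u(t)-e^{-it\lambda_1}\psi_1\|\le2\eta t$. Hence $p(t)=e^{it\lambda_2}\langle u(t),\psi_2\rangle$ satisfies
$$\big|\,i\dot p-\eta\beta\cos(k\cdot\varphi+t\,k\cdot\omega)\,e^{it(\lambda_2-\lambda_1)}\big|\le\zeta+2\eta^2t.$$
The integral over $[0,t]$ of the oscillating factor is $\frac t2e^{-ik\cdot\varphi}+O(1+\zeta t^2)$. At $t=\alpha/\eta$, with $\alpha=|\beta|/4$, we get
$$\big|\,i(p(t)-p(0))-\tfrac12\alpha\beta e^{-ik\cdot\varphi}\big|\le\alpha^2+C(\eta+\zeta/\eta).$$
Subtract the results for $\varphi=0$ and $\varphi=\varphi'$. Since $k\cdot\varphi'=\pi$ and $\alpha|\beta|-2\alpha^2=|\beta|^2/8$, the claim follows. ∎

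### 5.2. A tunable resonator

The next lemma, proved in Appendix B, adjusts one eigenvalue gap of the one dimensional oscillator. As in the classical example of von Neumann and Wigner, the potential oscillates together with the eigenfunctions.

**Lemma 5.2.** *There are $c_0\in(0,1)$ and an integer $C_0$ with the following property. Let $j\ge1$ and $m\ge C_0j$ be integers, and let $|\delta|\le c_0$. Then there are real functions $\mathsf a,\mathsf b\in C_c^\infty((\sqrt m/4,\sqrt m))$ and a real number $z$, with*
$$|\mathsf a|,|\mathsf b|\le1,\qquad|\mathsf a'|,|\mathsf b'|\le C_0\sqrt m,\qquad|z|\le\min(C_0|\delta|,1/2),$$
*such that $-\partial_x^2+x^2+z\mathsf a$ has normalized eigenfunctions $\psi_1,\psi_2$, with eigenvalues $\lambda_1,\lambda_2$, satisfying*
$$|\lambda_1-2m-1|\le1,\qquad\lambda_2-\lambda_1=2j+\delta,\qquad|\langle\mathsf b\psi_1,\psi_2\rangle|\ge c_0.$$

We also use the Plancherel–Rotach formula [S, Theorem 8.22.9]. Uniformly for $q\ge1$ and $|x|\le\sqrt q$,
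$$h_q(x)=\sqrt{2/\pi}\,(2q+1-x^2)^{-1/4}\big(\cos\Theta_q(x)+O(1/q)\big), \tag{5.3}$$
where $\Theta_q(x)=\int_0^x\sqrt{2q+1-y^2}\,dy-q\pi/2$.

### 5.3. Construction of the potential

Let $K_*$ be a large constant. Consider all triples $(k,\Omega,\varepsilon')$ such that $K:=|k|\ge K_*$ and
$$\Omega,\varepsilon'\in e^{-3K}\mathbb Z,\qquad0<\varepsilon'\le1,\qquad1\le\Omega\le7K,\qquad\operatorname{dist}(\Omega,4\mathbb Z)\le\varepsilon'K^{-n}. \tag{5.4}$$
Enumerate them by $\nu\ge1$ so that $K_\nu:=|k_\nu|$ is nondecreasing. Counting the triples gives $\nu\le e^{CK_\nu}$. We drop the index $\nu$ when no confusion can arise.

Let $\varkappa=1$ if $d=1$ and $\varkappa=2$ otherwise. Write $\Omega=\varkappa(2j+\delta)$, where $2\varkappa j$ is the multiple of $4$ nearest to $\Omega$. Then $1\le j\le4K$ and $|\delta|\le\varepsilon'K^{-n}\le c_0$. Apply Lemma 5.2, with $m=m_\nu$ chosen below, and define
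$$v_\nu(\varphi,y)=\frac{\varkappa z}{\varepsilon'}\,\mathsf a(y)+e^{-2K}\cos(k\cdot\varphi)\,\mathsf b(y). \tag{5.5}$$
Note that $|z/\varepsilon'|\le C_0K^{-n}$.

**The case $d=1$.** Take $m_0=1$ and $m_\nu=\lceil e^{12K_\nu}\rceil m_{\nu-1}$, and set
$$V(\varphi,x)=\sum_\nu v_\nu(\varphi,x).$$
The supports are disjoint and tend to infinity. Since $\ln m_\nu\le e^{CK_\nu}$, we have $L_2(x)\le CK_\nu$ on the $\nu$-th support. There we also have $\sqrt{m_\nu}\le4|x|$. Hence $V_0\in X_{2,n}\cap Y_n$, and for $k\ne0$ the norm of $V_k$ in this space is at most $C|k|^ne^{-2|k|}$.

**The case $d\ge2$.** Take $m_\nu=C_0j$. Let $\mathcal Y_\ell$ be a normalized spherical harmonic of degree $\ell$, and $r=|x|$. On functions $r^{-(d-1)/2}f(r)\mathcal Y_\ell(x/r)$, the operator $T$ acts as
$$-\partial_r^2+\frac{R^4}{r^2}+r^2,\qquad R^4=\Big(\ell+\frac{d-2}2\Big)^2-\frac14.$$
These radii $R$ meet every unit interval beyond some $R_0>0$. Choose such a radius $R_\nu\in R_{\nu-1}+e^{16K_\nu}+[0,1]$, and set
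$$V(\varphi,x)=\sum_\nu v_\nu\big(\varphi,\sqrt2\,(|x|-R_\nu)\big).$$
The shells $\big||x|-R_\nu\big|\le e^{4K_\nu}$ are disjoint, and the $\nu$-th one contains the support of the $\nu$-th term. Since $R_\nu\le e^{CK_\nu}$, we have $L_1(x)\le CK_\nu$ on that shell. Hence $V_0\in X_{1,n}$ and $\|V_k\|_{X_{1,n}}\le C|k|^ne^{-2|k|}$ for $k\neq0$. The gradient of the $\nu$-th term is $O(K_\nu^{1/2-n})$.

In both cases $V$ has the regularity and the decay stated in Theorem 1.4.

### 5.4. End of the proof

By the Khintchine–Groshev theorem [Sp, Chapter 1], for almost every $\omega$,
$$\liminf_{|k|\to\infty}|k|^n\operatorname{dist}(k\cdot\omega,4\mathbb Z)=0.$$
The set $\{\omega\in\mathcal D:|k\cdot\omega|\le|k|^{-n}\}$ has measure $O(|k|^{-n-1})$. By the Borel–Cantelli lemma, almost every $\omega$ belongs to only finitely many of these sets. Fix $\omega$ with both properties, and fix $0<\varepsilon\le1$.

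Changing $k$ into $-k$ if necessary, we find infinitely many $k$ with
$$k\cdot\omega\ge3,\qquad\operatorname{dist}(k\cdot\omega,4\mathbb Z)\le\tfrac\varepsilon2|k|^{-n}.$$
For each such $k$ with $K=|k|$ large, there is a triple (5.4) satisfying
$$|\Omega-k\cdot\omega|\le e^{-3K},\qquad|\varepsilon'-\varepsilon|\le e^{-3K}.$$
Let $\nu$ be its index, and let $\psi_l,\lambda_l$ be the associated eigenpairs from Lemma 5.2. We verify (5.2) with
$$\eta=\varepsilon e^{-2K},\qquad\zeta=CKe^{-3K}.$$
Replacing $\varepsilon$ by $\varepsilon'$ in front of the first term of (5.5) costs only $O(e^{-3K})$.

**The case $d=1$.** It remains to bound $\|(V-v_\nu)\psi_l\|$. The function $V-v_\nu$ is uniformly bounded and is supported in
$$\{|x|\le\sqrt{m_{\nu-1}}\}\cup\{|x|\ge\sqrt{m_{\nu+1}}/4\}.$$
With $m=m_\nu$, the eigenvalue equation gives $\|W_m^{-1}\psi_l\|\le CK$. For $1\le R\le\sqrt{m/2}$, we use (5.3) for $q\ge m/2$ and the trivial bound for $q<m/2$ to get
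$$\|\mathbf 1_{|x|\le R}W_m\|^2\le\sum_q\langle q-m\rangle^{-2}\|\mathbf 1_{|x|\le R}h_q\|^2\le CR/\sqrt m.$$
For any $R>0$, (3.1) gives $\|\mathbf 1_{|x|\ge R}W_m\|\le C\sqrt m/R$. By the choice of the $m_\nu$, it follows that $\|(V-v_\nu)\psi_l\|\le CKe^{-3K}$. This proves (5.2).

**The case $d\ge2$.** Put $y=\sqrt2(r-R_\nu)$ and $\Lambda=e^{4K}$. Let $\chi\in C_c^\infty((-1,1))$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[-1/2,1/2]$. With $\ell$ corresponding to $R_\nu$, define
$$\tilde\psi_l=2^{1/4}r^{-(d-1)/2}\chi(y/\Lambda)\psi_l(y)\,\mathcal Y_\ell(x/r),\qquad\tilde\lambda_l=2R_\nu^2+2\lambda_l.$$
Then $\|\tilde\psi_l\|\le1$, $\tilde\lambda_2-\tilde\lambda_1=\Omega$, and $\langle\mathsf b\tilde\psi_1,\tilde\psi_2\rangle=\langle\mathsf b\psi_1,\psi_2\rangle$. The other terms of $V$ vanish on the support of $\tilde\psi_l$. On that support,
$$-\partial_r^2+R_\nu^4r^{-2}+r^2=2R_\nu^2+2(-\partial_y^2+y^2)+O(\Lambda^3/R_\nu),$$
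and the remainder is a function of size $O(e^{-4K})$. The commutator with the cutoff contributes at most $C\Lambda^{-1}(1+\|\psi_l'\|)\le C\sqrt K\,e^{-4K}$. So (5.2) holds for $\tilde\psi_l$ and $\tilde\lambda_l$.

In both cases $\eta\to0$ and $\zeta/\eta\to0$ along our sequence of $k$. By Lemma 5.1, for all large $k$ in this sequence,
$$\sup_t\big\|U(t,0)-U\big(t,\pi k/(k\cdot k)\big)\big\|\ge c_0^2/16.$$
This contradicts (5.1), so (1.1) is not reducible. ∎

## Appendix A. Proof of Lemma 2.1

Write $u_w=P_wu$. Assertion (1) follows from $\|Qu\|\le|Q|\sum_w\|u_w\|\le C|Q|\,\|Tu\|$.

Since $P_{w'}[T,S]u_w=(w'-w)P_{w'}Su_w$, we have
$$\sum_{w'}\langle w-w'\rangle^2\|P_{w'}Su_w\|^2\le|S|_+^2\,g(w)^2\|u_w\|^2. \tag{A.1}$$
The Cauchy–Schwarz inequality in $(w,w')$ then gives
$$|\langle Su,v\rangle|\le|S|_+\|u\|\Big(\sum_{w,w'}\langle w-w'\rangle^{-2}\|v_{w'}\|^2\Big)^{1/2}\le C|S|_+\|u\|\,\|v\|.$$
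The identity $TS=ST+[T,S]$ and assertion (1) give the bound on $\mathcal H^2$. Interpolation proves (2).

For (3), we have $\|SQP_w\|\le\|S\|\,\|QP_w\|$. By (A.1) and the Cauchy–Schwarz inequality,
$$\|QSu_w\|\le|Q|\sum_{w'}\|P_{w'}Su_w\|\le C|Q|\,|S|_+\,g(w)\|u_w\|.$$
Both norms are invariant under taking adjoints, so the same bounds hold for $(SQ)^*$ and $(QS)^*$. The last estimate follows from $[T,SS']=[T,S]S'+S[T,S']$. ∎

## Appendix B. Proof of Lemma 5.2

All constants here are absolute. Let $1\le j\le m$, $u=h_m$ and $v=h_{m+j}$. Write $\Theta=\Theta_m$, $\tilde\Theta=\Theta_{m+j}$ and $I=[\sqrt m/2,3\sqrt m/4]$. By (5.3), on $I$,
$$uv=\varrho\big(\cos\Theta\cos\tilde\Theta+O(j/m)\big),$$
$$u^2-v^2=\varrho\big(\sin(\tilde\Theta+\Theta)\sin(\tilde\Theta-\Theta)+O(j/m)\big),$$
where $\varrho=\frac2\pi(2m+1-x^2)^{-1/2}\asymp m^{-1/2}$.

On $I$, the derivatives of $\Theta$, $\tilde\Theta$ and $\tilde\Theta+\Theta$ are comparable to $\sqrt m$. The derivative of $\tilde\Theta-\Theta$ is comparable to $j/\sqrt m$. Both quantities are at least $c/|I|$. Each of the four trigonometric factors is therefore smaller than $t$ in modulus on a set of measure at most $Ct|I|$.

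Fix $t$ small, and then take $m/j$ large. We find that $|uv|$ and $|u^2-v^2|$ are at least $cm^{-1/2}$ on half of $I$.

Choose $\chi\in C_c^\infty((1/4,1))$ with $\chi\ge0$ and $\chi=1$ on $[1/2,3/4]$. For a small constant $c_1$, put
$$\mathsf a=c_1\sqrt m\,\chi(x/\sqrt m)(v^2-u^2),\qquad\mathsf b=c_1\sqrt m\,\chi(x/\sqrt m)\,uv.$$
The required bounds on $\mathsf a$, $\mathsf b$ and their derivatives follow from (5.3) and $h_q'=xh_q-\sqrt{2q+2}\,h_{q+1}$. Moreover,
$$\int\mathsf a\,(v^2-u^2)\ge c_2,\qquad\int\mathsf b\,uv\ge c_2 \tag{B.1}$$
for some $c_2>0$.

Let $|z|\le1/2$. By the min-max principle, the $q$-th eigenvalue $e_q(z)$ of $T+z\mathsf a$ is continuous in $z$ and lies within $|z|$ of $2q+1$. On $h_q^\perp$, the inverse of $T-e_q(z)$ has norm at most one. So a normalized eigenfunction $\phi_q$ can be chosen with $\|\phi_q-h_q\|\le2|z|$. Pairing the eigenvalue equation with $h_q$ gives, uniformly in $q$,
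$$e_q(z)=2q+1+z\langle\mathsf ah_q,h_q\rangle+O(z^2).$$
Hence
$$e_{m+j}(z)-e_m(z)-2j=z\int\mathsf a\,(v^2-u^2)+O(z^2).$$
By (B.1) and the intermediate value theorem, if $|\delta|$ is small, the left side equals $\delta$ for some $|z|\le2|\delta|/c_2$. Take $\psi_1=\phi_m$ and $\psi_2=\phi_{m+j}$. Then $|\langle\mathsf b\psi_1,\psi_2\rangle|\ge c_2-4|z|$, which is at least $c_0$ if $c_0$ is small enough. ∎

## References

[BDM] R. Bhatia, C. Davis, A. McIntosh, *Perturbation of spectral subspaces and solution of linear operator equations*, Linear Algebra Appl. 52/53 (1983), 45–67.

[BG] D. Bambusi, S. Graffi, *Time quasi-periodic unbounded perturbations of Schrödinger operators and KAM methods*, Comm. Math. Phys. 219 (2001), 465–480.

[EK] L. H. Eliasson, S. B. Kuksin, *On reducibility of Schrödinger equations with quasiperiodic in time potentials*, Comm. Math. Phys. 286 (2009), 125–135.

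[F] G. B. Folland, *Harmonic Analysis in Phase Space*, Princeton University Press, 1989.

[GP] B. Grébert, E. Paturel, *On reducibility of quantum harmonic oscillator on $\mathbb R^d$ with quasiperiodic in time potential*, Ann. Fac. Sci. Toulouse Math. 28 (2019), 977–1014.

[GT] B. Grébert, L. Thomann, *KAM for the quantum harmonic oscillator*, Comm. Math. Phys. 307 (2011), 383–427.

[HW] E. Haus, Z. Wang, *On the reducibility of the 1d quantum harmonic oscillator with a quasi-periodic bounded potential*, arXiv:2509.01484.

[KT] H. Koch, D. Tataru, *$L^p$ eigenfunction bounds for the Hermite operator*, Duke Math. J. 128 (2005), 369–392.

[LW1] Z. Liang, Z. Wang, *Reducibility of quantum harmonic oscillator on $\mathbb R^d$ perturbed by a quasi-periodic potential with logarithmic decay*, arXiv:2111.11678.

[LW2] Z. Liang, Z. Wang, *Reducibility of 1-D quantum harmonic oscillator with decaying conditions on the derivative of perturbation potentials*, arXiv:2111.11679.

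[S] G. Szegő, *Orthogonal Polynomials*, 4th ed., Amer. Math. Soc., 1975.

[Sp] V. G. Sprindžuk, *Metric Theory of Diophantine Approximations*, Winston, 1979.

[WL] Z. Wang, Z. Liang, *1d quantum harmonic oscillator perturbed by a potential with logarithmic decay*, arXiv:1605.05480.
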